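\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,hyperref,cleveref}
\usepackage{fullpage}
\usepackage{framed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lab}{Lab}

\title{Maximum Balanced Biclique is Hard to Approximate\\ within $n/2^{(\log n)^{3/4+\gamma}}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
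The Maximum Balanced Biclique (MBB) problem asks for the largest $K_{k,k}$ in a bipartite graph whose sides have size $n$. We prove that, for every $\gamma>0$, no quasi-polynomial-time algorithm approximates MBB within $n/2^{(\log n)^{3/4+\gamma}}$, unless NP has randomized subexponential-time algorithms. Under the same assumption, Khot~\cite{Kho06} had ruled out a factor of $n^{c}$ for some small $c>0$. Our factor equals the one that Khot and Ponnuswami~\cite{KP06} obtained for Maximum Clique, and it holds for Maximum Edge Biclique as well.
\end{abstract}

\section{Introduction}

For \emph{Maximum Clique}, efficient algorithms can save very little over the trivial approximation ratio $n$. A ratio of $n^{1-\eps}$ is NP-hard to achieve~\cite{Has99,Zuc07}. If NP has no randomized quasi-polynomial-time algorithms, then Khot and Ponnuswami~\cite{KP06} exclude even $n/2^{(\log n)^{3/4+\gamma}}$, for every $\gamma>0$. In the other direction, Feige~\cite{Fei04} attains $n/\tilde\Omega((\log n)^3)$ in polynomial time, and Lovett~\cite{Lov26} recently attained $n/2^{\Omega((\log n)^{1/3})}$ in quasi-polynomial time.

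This paper concerns the bipartite analogue, \emph{Maximum Balanced Biclique (MBB)}. The input is a bipartite graph with $n$ vertices per side, and we seek a $k$-biclique (a copy of $K_{k,k}$) with $k$ as large as possible. In the related \emph{Maximum Edge Biclique (MEB)} problem, the two sides of the biclique may differ in size and we maximize its number of edges.

Algorithms for MBB have caught up with those for cliques. Improving on Chalermsook et al.~\cite{CJO20}, Manurangsi~\cite{Man26} matched Feige's ratio up to a factor $O(\log\log n)$. Lovett's ratio also carries over, through the matching technique of~\cite{CJO20}.\footnote{Split $K_{n,n}$ into $n$ perfect matchings. One of them has at least $k^2/n$ edges inside a given $k$-biclique. These edges form a clique in the graph on the matched edges of the input in which two edges are adjacent when they span a $K_{2,2}$. So the density of the optimum is at worst squared.}

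Lower bounds have lagged far behind. Early results~\cite{Fei02,FK04} used average-case or strong running-time hypotheses. Khot~\cite{Kho06} introduced quasi-random PCPs and showed that MBB is hard to approximate within $n^c$, for some $c>0$, provided that
\begin{equation}\label{eq:assumption}
\mathrm{NP}\not\subseteq\bigcap_{\eps>0}\mathrm{BPTIME}\big(2^{N^\eps}\big).
\end{equation}
The factor $n^{1-\eps}$ was later obtained from a strong form of the Unique Games Conjecture~\cite{BGHKK17} and from the Small Set Expansion Hypothesis~\cite{Man18}. None of these results excludes a ratio such as $n^{1-1/\log\log n}$.

\subsection{Our Contribution}

We show that Khot's assumption already gives the full Khot--Ponnuswami factor.

\begin{theorem}[Main Theorem]\label{thm:main}
Assume \eqref{eq:assumption}. For every constant $\gamma>0$, no randomized quasi-polynomial-time algorithm approximates Maximum Balanced Biclique, or Maximum Edge Biclique, within a factor of $n/2^{(\log n)^{3/4+\gamma}}$.
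\end{theorem}

Under \eqref{eq:assumption}, the best quasi-polynomial-time ratio for MBB is therefore $n/2^{(\log n)^{\Theta(1)}}$, with an exponent between $1/3$ and $3/4$. Our reduction takes subexponential time. It does not prove NP-hardness, and \eqref{eq:assumption} is stronger than the assumption of~\cite{KP06}.

\paragraph{Proof Overview.}
The vertices of our graph are subsets of a universe $\Omega$, and a left vertex is adjacent to a right vertex when the two subsets are disjoint. A biclique then corresponds to two disjoint sets $S_0,S_1\subseteq\Omega$, each of which contains many vertices. Nearly all of the work goes into the following statement, which is a quasi-random PCP in the spirit of~\cite{Kho06}.

\begin{theorem}[Main Test]\label{thm:test}
Fix $\theta\in(0,1/10]$. There is a randomized algorithm that takes a 3CNF formula on $N$ variables, with $N$ large, and outputs a power of two $f\in[N^{\theta/3},N^\theta]$, a set $\Omega$ with $\log|\Omega|\le f^{3+3\theta}$, and a sampler for a random subset $Q\subseteq\Omega$. Both the algorithm and the sampler run in time $2^{O(f^4)}$. With probability at least $0.99$:
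\begin{itemize}
\item \textbf{Completeness:} If the formula is satisfiable, then there are disjoint $S_0,S_1\subseteq\Omega$ with $\Pr[Q\subseteq S_b]\ge2^{-f^{1+\theta}}$ for both $b\in\{0,1\}$.
\item \textbf{Soundness:} If it is not, then for all disjoint $S_0,S_1\subseteq\Omega$ we have $\Pr[Q\subseteq S_b]\le2^{-f^2/4}$ for some $b\in\{0,1\}$.
\end{itemize}
\end{theorem}

Each vertex will be the union of roughly $f^2$ independent copies of $Q$. This gives $\log n\approx f^4$ and a gap of about $n/2^{f^3}$, which explains the exponent $3/4$.

As in~\cite{Kho06}, we must start from a \emph{homogeneous} problem, because a set $S_0$ cannot be forced to respect affine constraints. We use the following one.

\begin{theorem}[Rank Gap]\label{thm:rank}
There is a randomized polynomial-time algorithm that takes a 3CNF formula on $N$ variables, with $N$ large, and outputs a linear space $\cZ$ of matrices over $\F_2$. With probability at least $0.99$: if the formula is satisfiable, then $\cZ$ contains a matrix of rank one; otherwise, every nonzero matrix in $\cZ$ has rank greater than $N$.
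\end{theorem}

Rank gaps of this kind go back to Khot and Saket~\cite{KS17}. Guruswami, Ren and Tang~\cite{GRT26} use moment matrices of growing degree to obtain an almost polynomial gap under subexponential-time reductions. We need a gap that is polynomial in the size of the matrices. We get it from moments of degree five, by adding many dummy variables and almost as many random quadratic equations.

\paragraph{Why the Natural Test Fails.}
A typical PCP has many local \emph{views}, and it stores the Hadamard code of a label for each view. Let $\Omega$ be the set of proof positions and let $Q$ be the set of queries, as in the clique reduction of~\cite{FGLSS96}. The intended $S_b$ is the set of positions holding the bit $b$. The graph test of Samorodnitsky and Trevisan~\cite{ST00} reads $f$ views, uses $O(f)$ free bits, and has soundness about $2^{-f^2}$ against ordinary proofs.

In the bipartite setting, however, one can put the whole tables of half of the views in $S_0$ and the remaining tables in $S_1$. Each set then contains $Q$ with probability about $2^{-f}$, whatever the formula is. To defeat this strategy, we must query $f^2$ views that behave independently, up to an error of $2^{-\Omega(f^2)}$. The honest answers at all of these views must still be determined by about $f$ bits.

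\paragraph{Our Test.}
Our views are subspaces of $\K^m$ for a very large field $\K$, and our labels are tuples of multilinear forms in constantly many arguments. We choose pairs of vectors $x_j^0,x_j^1$ for $j\le s\approx2\log f$. For every $y\in\{0,1\}^s$, we query the view spanned by $x_1^{y_1},\dots,x_s^{y_s}$ and a few shared vectors. A multilinear form evaluated at basis vectors depends on only $O(1)$ bits of $y$, and this keeps the number of free bits small. But a view does not reveal the basis that generated it. We show that, for this reason, the $2^s$ views sample any set of subspaces almost as well as independent views do (\Cref{lem:cube}).

The remaining strategies correspond to nonzero Fourier coefficients of the tables. A graph test and a low-degree test show that the dangerous coefficients come from global matrices, and a sum-check~\cite{LFKN92} forces those matrices to satisfy the equations defining $\cZ$. Finally, we shift all queries along a random $\K$-line. A matrix of rank one is unaffected by these shifts with probability at least $2^{-f}$, and a matrix of large rank with probability only about $2^{-f^2}$. The full test is in \Cref{fig:test}.

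\section{Preliminaries}

Logarithms are to base two. Throughout, $\K$ is a finite field with $q$ elements. We often use the Schwartz--Zippel bound: a nonzero polynomial of degree $g$ vanishes at a uniformly random point with probability at most $g/q$.

\subsection{Random Subspaces and the Low-Degree Test}

\begin{lemma}\label{lem:subspace}
Let $W$ be a uniformly random $d$-dimensional subspace of $\K^m$, and draw $j<d$ independent uniform vectors from $W$. They are linearly independent with probability at least $1-1/q$, and their joint distribution is within statistical distance $O(1/q)$ of uniform on $(\K^m)^j$.
\end{lemma}

\begin{proof}
A dependence has probability at most $\sum_{i<j}q^{i-d}\le1/q$. The same bound holds for uniform vectors of $\K^m$. Conditioned on linear independence, the two distributions coincide by symmetry.
\end{proof}

We use the list-decoding form of the plane-versus-point test of Raz and Safra.\footnote{In~\cite{MR08} the list may depend on the plane polynomials; it has size at most $8/\eta$ and error at most $\eta/2$. To remove the dependence, take all polynomials that agree with $H$ on at least an $\eta^2/16$ fraction of the points. There are at most $32/\eta^2$ of them, and the omitted polynomials add at most $\eta/2$ to the error.}

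\begin{theorem}[\cite{RS97,MR08}]\label{thm:ldt}
There is a constant $c_0$ such that the following holds whenever $\ell\ge3$, $g\ge1$, $\eta\in(0,1/2)$ and $q\ge(\ell g/\eta)^{c_0}$. For every $H:\K^\ell\to\K$, there is a list $\cL$ of at most $32/\eta^2$ polynomials of degree at most $g$ with this property. For every assignment of a polynomial $P_\Pi$ of degree at most $g$ to each affine plane $\Pi$,
\[
\Pr_{\Pi,\ u\in\Pi}\big[P_\Pi(u)=H(u)\text{ and }H(u)\notin\{P(u):P\in\cL\}\big]\le\eta .
\]
\end{theorem}

\subsection{Cube Sampling Lemma}

The next lemma handles the strategy that splits the views between $S_0$ and $S_1$.

\begin{lemma}[Cube Sampling]\label{lem:cube}
Let $s$ be a power of two, and let $G:(\K^m)^s\to[0,1]$ depend only on the span of its arguments. If $x_j^0,x_j^1\in\K^m$ for $j\in[s]$ are independent and uniform, then
\[
\E\prod_{y\in\{0,1\}^s}G(x_1^{y_1},\dots,x_s^{y_s})\le(\E G)^{2^s}+\frac{7s2^s}{\sqrt q}.
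\]
\end{lemma}

\begin{proof}
There are three steps.
\begin{enumerate}
\item \textbf{Rectangles:} Let $X,Y$ be independent uniform $m\times a$ matrices. Let $F(X,Y)\in[0,1]$ depend only on the column span of $Z=(X,Y)$. We claim that all $[0,1]$-valued functions $u,v$ satisfy
\begin{equation}\label{eq:rect}
\big|\E[F(X,Y)u(X)v(Y)]-\E F\cdot\E u\cdot\E v\big|\le7/\sqrt q .
\end{equation}
Let $B=(B_1,B_2)$ be a uniform $2a\times2a$ matrix, split into two groups of $a$ columns. Put $\bar u(Z)=\E_{B_1}u(ZB_1)$ and $\bar v(Z)=\E_{B_2}v(ZB_2)$. The matrix $B$ is invertible with probability at least $1-2/q$. In that case $ZB$ is uniform and $F(ZB)=F(Z)$. Hence
\[
\big|\E[F(X,Y)u(X)v(Y)]-\E[F(Z)\bar u(Z)\bar v(Z)]\big|\le2/q .
\]
Applying this with $F=1$, once with $v=u$ and once with $v=1$, gives $\E(\bar u-\E u)^2\le6/q$. The same holds for $v$. So the left side of \eqref{eq:rect} is at most $2/q+2\sqrt{6/q}\le7/\sqrt q$.

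\item \textbf{Grids:} For independent uniform $X_1,\dots,X_j,Y_1,\dots,Y_j$, we have
\begin{equation}\label{eq:grid}
\E\prod_{i,i'\in[j]}F(X_i,Y_{i'})\le(\E F)^{j^2}+7j^2/\sqrt q .
\end{equation}
This is the usual counting argument for quasi-random graphs~\cite{CGW89}. Replace the factors by $\E F$ one at a time. When everything except $X_i,Y_{i'}$ is fixed, the product of the other factors has the form $u(X_i)v(Y_{i'})$, so \eqref{eq:rect} bounds each change.

\item \textbf{Merging:} Given a partition of $[s]$ into blocks, draw $2^a$ independent uniform $m\times a$ matrices for each block of size $a$. Define the \emph{value} of the partition as the expected product of $G$ over all ways to choose one matrix per block. The partition into singletons has the value that we want to bound. The partition with one block has value $(\E G)^{2^s}$.

Take two blocks of the same size $a$, and fix the matrices of all other blocks. Let $F(X,Y)$ be the product of $G$ over all choices for the other blocks, with $X,Y$ placed in these two. It depends only on the span of $(X,Y)$. The conditional value is the left side of \eqref{eq:grid} with $j=2^a$, and after merging the two blocks it is exactly $(\E F)^{j^2}$. So a merge lowers the value by at most $7\cdot2^s/\sqrt q$. Since $s$ is a power of two, $s-1$ such merges lead to a single block. \qedhere
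\end{enumerate}
\end{proof}

\section{The Rank Gap and Proof of \Cref{thm:rank}}

The random equations below are reminiscent of Valiant--Vazirani hashing~\cite{VV86}. Their role is to make every low-rank moment matrix flat. Once it is flat, commuting operators produce a genuine solution, as in the theory of flat extensions~\cite{CF96}.

\begin{proof}[Proof of \Cref{thm:rank}]
Using one extra variable per clause, write the formula as quadratic equations over $\F_2$ in $N_1=N^{O(1)}$ variables. Add $t=10N(N_1+N^2)$ dummy variables, and homogenize with a variable $z_0$. Let $\Phi$ consist of the resulting quadratic forms, the forms $z_i^2+z_0z_i$ for all variables $z_i$, and $t-10$ independent uniformly random quadratic forms in all $1+N_1+t$ variables.

Let $\cP_j$ be the space of homogeneous polynomials of degree $j$. A \emph{solution of degree $j$} is a linear map $\lambda:\cP_j\to\F_2$ that vanishes on $p\cdot\cP_{j-2}$ for every $p\in\Phi$. For $w\in\cP_i$, let $w\circ\lambda$ be the functional $w'\mapsto\lambda(ww')$ on $\cP_{j-i}$. Define
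\[
\supp\lambda=\{w\circ\lambda:w\in\cP_{j-1}\}\subseteq\cP_1^*.
\]
The support of a space of functionals is the sum of the supports of its members.

The space $\cZ$ consists of the matrices $(\lambda(z_iw))_{i,w}$, where $w$ runs over the monomials of degree four and $\lambda$ runs over the solutions of degree five. The rank of such a matrix is $\dim\supp\lambda$.

\paragraph{Completeness.} Fix a satisfying assignment with $z_0=1$. Each of the $2^t$ settings of the dummy variables satisfies the random equations with probability $2^{10-t}$, and these events are pairwise independent. By Chebyshev's inequality, one of them occurs with probability at least $1-2^{-10}$. Evaluation at that point gives a matrix of rank one.

\paragraph{Soundness.} We first show that, with probability $1-o(1)$, every space $\cT$ of solutions of degree two with $\dim\supp\cT\le N$ satisfies
\begin{equation}\label{eq:hall}
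\dim\cT\le\dim\supp\cT .
\end{equation}
A violation gives a space $U\subseteq\cP_1^*$ of dimension $h\le N$ and $h+1$ linearly independent solutions supported in $U$. There are at most $2^{h(1+N_1+t)}$ choices of $U$. Given $U$, there are at most $2^{h^2(h+1)}$ choices of the functionals, since each is a symmetric matrix in $U\otimes U$. They vanish on all the random forms with probability $2^{-(h+1)(t-10)}$. The failure probability is thus at most
\[
\sum_{h\le N}2^{h(N_1+11)+h^2(h+1)-(t-10)}=o(1).
\]

Assume \eqref{eq:hall}, and let $\lambda\ne0$ be a solution of degree five with $h=\dim\supp\lambda\le N$. We will show that the formula is satisfiable. Put $\cD_j=\cP_{5-j}\circ\lambda$. Row rank equals column rank, so $\dim\cD_4=\dim\cD_1=h$. Since $\supp\cD_2=\cD_1$, inequality \eqref{eq:hall} holds for every subspace of $\cD_2$. Call such a subspace \emph{tight} if equality holds.

Let $\cT,\cT'$ be tight, with supports $U,U'$. Then
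\[
\dim(\cT+\cT')+\dim(\cT\cap\cT')=\dim(U+U')+\dim(U\cap U').
\]
By \eqref{eq:hall}, each term on the left is at most the corresponding term on the right. So $\cT+\cT'$ and $\cT\cap\cT'$ are tight, and
\begin{equation}\label{eq:meet}
\dim(\cT\cap\cT')=\dim(U\cap U').
\end{equation}

Call a minimal nonzero tight subspace an \emph{atom}. Take a maximal family of atoms $\cT_1,\dots,\cT_e$ whose supports $U_1,\dots,U_e$ form a direct sum. We claim that every atom $\cT$ belongs to this family. By maximality, $\supp\cT$ meets $\bigoplus_iU_i$ nontrivially. By \eqref{eq:meet} and the minimality of $\cT$, it follows that $\cT\subseteq\sum_i\cT_i$. Write a nonzero member of $\cT$ as $\sum_i\mu_i$ with $\mu_i\in\cT_i$, and say $\mu_j\ne0$. This sum is a block-diagonal matrix, so its support contains $\supp\mu_j$. Thus $\supp\cT$ meets $U_j$ nontrivially, and \eqref{eq:meet} gives $\cT=\cT_j$.

Since the $U_i$ form a direct sum, some $\ell\in\cP_1$ is nonzero on each of them. This $\ell$ is then nonzero on the support of every nonzero tight subspace. Now let $0\ne\mu\in\cD_3$. The space $\cP_1\circ\mu$ has support $\supp\mu$, and it is tight because row rank equals column rank. Hence $\ell\circ\mu\ne0$. So $\mu\mapsto\ell\circ\mu$ is injective on $\cD_3$. It is also injective on $\cD_4$, since every nonzero $\mu\in\cD_4$ has $z_i\circ\mu\ne0$ for some $i$. Therefore
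\[
h=\dim\cD_4\le\dim\cD_3\le\dim\cD_2\overset{\eqref{eq:hall}}{\le}h,
\]
and both injections are bijections.

Define operators $X_i$ on $\cD_4$ by $\ell\circ(X_i\mu)=z_i\circ\mu$. Then $\ell^2\circ(X_iX_j\mu)=z_iz_j\circ\mu$. It follows that the $X_i$ commute and that $p(X)=0$ for all $p\in\Phi$. Also, $\ell(X)$ is the identity. A common eigenvector over the algebraic closure gives a point $\zeta$ with $\ell(\zeta)=1$ at which all of $\Phi$ vanishes. As $\zeta\neq0$, the equations $\zeta_i^2=\zeta_0\zeta_i$ force $\zeta_0\ne0$ and $\zeta_i/\zeta_0\in\{0,1\}$. These ratios satisfy the formula.
\end{proof}

\section{The Test and Proof of \Cref{thm:test}}

Run the algorithm of \Cref{thm:rank}, and assume that it succeeds. Let $s$ be the power of two with $N^\theta<2^s\le N^{2\theta}$, and set
\[
f=2^{s/2}/8,\qquad \delta=2^{-f^2},\qquad r=fs,\qquad q=2^{fr}=\delta^{-s},\qquad m=\lceil f^\theta\rceil .
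\]
Hidden constants may depend on $\theta$. Note that $1/q$ is smaller than any fixed power of $\delta$ once $N$ is large.

Let $\F$ be the field with $2^f$ elements, and let $\K$ be its extension of degree $r$. Write $\sigma(x)=x^{2^f}$, applied coordinatewise to vectors. Write $\Tr=\sum_{i<r}\sigma^i$ for the trace from $\K$ to $\F$, and $\tr$ for the trace from $\K$ to $\F_2$.

Choose a constant $D$ so that, after padding with zeros, the matrices in $\cZ$ have rows and columns indexed by $[m]^D$. We regard them as multilinear forms in $\Delta=2D$ vectors of $\K^m$. Put $g=3\Delta$ and $d=g+s$.

\subsection{Views and Labels}

Let $C(y_1,\dots,y_\Delta,w_1,\dots,w_\Delta)$ be a multilinear form over $\F_2$ such that the forms $C(\cdot,w)$ span $\cZ^\perp$ as $w$ runs over tuples of standard basis vectors. For a subspace $W\subseteq\K^m$ and $0\le i<r$, let
\[
W^{(i)}=\sigma^i(W)^D\times W^{g-D}.
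\]
We write its points as $(x_1,\dots,x_\Delta,y_1,\dots,y_\Delta,w_1,\dots,w_\Delta)$. A \emph{certificate on $W^{(i)}$} consists of
\begin{itemize}
\item a function $M$ that depends only on $x_1,\dots,x_\Delta$ and is multilinear in them, and
\item for each $l\in[\Delta]$, an $m\times m$ matrix $B_l$ of functions that depend only on $x_{>l},y_{>l},w$ and are multilinear in them,
\end{itemize}
such that the following identities hold on $W^{(i)}$:
\begin{equation}\label{eq:sumcheck}
x_1^{\mathsf T}B_1y_1=M(x)C(y,w),\qquad
x_l^{\mathsf T}B_ly_l=\sum_j(B_{l-1})_{jj}\quad(2\le l\le\Delta),\qquad
\sum_j(B_\Delta)_{jj}=0 .
\end{equation}
A certificate thus has $\tau=1+\Delta m^2$ scalar \emph{tables}, each a polynomial of degree at most $g$.

A \emph{label} of $W$ is a tuple $\alpha=(\alpha_0,\dots,\alpha_{r-1})$, where $\alpha_i$ is a certificate on $W^{(i)}$. The labels form a $\K$-vector space $\Lab(W)$. A \emph{global label} is a label of $\K^m$. It restricts to a label of every subspace.

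For $a\in W^g$, let $a^{(i)}\in W^{(i)}$ be obtained by applying $\sigma^i$ to the first $D$ vectors of $a$. The \emph{value} $\alpha(a)\in\Sigma:=\K^{r\tau}$ lists, for each $i$, all tables of $\alpha_i$ evaluated at $a^{(i)}$. By multilinearity, a label is determined by its values at the $g$-tuples drawn from any basis of $W$.

For $c\in\K$, let $\nu_c\in\Sigma$ have the entry $\sigma^i(c)$ at the table $M$ of the $i$-th certificate, for each $i$, and zeros elsewhere. Call $v\in\Sigma$ \emph{low-rank} if the $\F$-linear map $c\mapsto\ip{\nu_c}{v}$ has rank less than $f$. If $v$ is not low-rank, then
\begin{equation}\label{eq:noise}
\Pr_c[\ip{\nu_c}{v}=0]\le|\F|^{-f}=\delta .
\end{equation}

\begin{lemma}[Global Labels]\label{lem:global}
Let $a$ be uniform in $(\K^m)^g$.
\begin{enumerate}
\item If the formula is satisfiable, then some global label $\alpha^*$ has $\Pr_a[\alpha^*(a)=0]=O(1/q)$, and $\Pr_c[\ip{\nu_c}{\alpha^*(a)}=0]\ge2^{-f}$ for every $a$.
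\item Otherwise, for every nonzero global label $\alpha$, the value $\alpha(a)$ is low-rank with probability at most $2D/(\delta q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $W=\K^m$, the first two identities of \eqref{eq:sumcheck} determine each $B_l$ linearly from $M$. By induction on $l$, they give
\[
\sum_j(B_l)_{jj}=\sum_{j_1,\dots,j_l\in[m]}M(e_{j_1},\dots,e_{j_l},x_{>l})\,C(e_{j_1},\dots,e_{j_l},y_{>l},w).
\]
The last identity therefore says that $M$ lies in the $\K$-span of $\cZ$. So global labels correspond exactly to tuples $(M_0,\dots,M_{r-1})$ of matrices from this span. With $X=a_1\otimes\dots\otimes a_D$ and $X'=a_{D+1}\otimes\dots\otimes a_{2D}$, we have
\[
\ip{\nu_c}{\alpha(a)}=\ip{\Lambda(cX)}{X'},\qquad\text{where }\Lambda(u)=\sum_{i<r}M_i^{\mathsf T}\sigma^i(u).
\]

For the first part, let every $M_i$ equal a rank-one matrix $pp'^{\mathsf T}\in\cZ$. The expression above becomes $\Tr(c\ip pX)\cdot\ip{p'}{X'}$, which vanishes for at least a $2^{-f}$ fraction of all $c$. Moreover, $\ip pX\ip{p'}{X'}$ is an entry of $\alpha^*(a)$, and it vanishes with probability at most $2D/q$.

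For the second part, fix $i$ with $M_i\ne0$. For some $\beta\in\K$, the entrywise trace $\tr(\beta M_i)$ is a nonzero member of $\cZ$. Its rank over $\F_2$ is at most $\log q$ times the rank of $M_i$ over $\K$. Hence $M_i$ has rank at least $N/\log q\ge f$. The vectors $(\sigma^j(c))_{j<r}$ span $\K^r$, because distinct automorphisms are linearly independent. Taking $u$ to be a multiple of a standard basis vector, we see that the $\K$-span of the image of $\Lambda$ contains every row of $M_i$. So the image of the $\F$-linear map $\Lambda$ contains an $\F$-subspace of dimension $f$.

That subspace has $1/\delta$ elements. Thus $\ip{\cdot}{X'}$ is injective on it, except with probability $D/(\delta q)$. Fix such an $X'$. The kernel of $u\mapsto\ip{\Lambda(u)}{X'}$ now has codimension at least $f$ over $\F$. So there is an $f$-dimensional $\F$-space $V$ such that $\Tr\ip uv=0$ for all $v\in V$ and all $u$ in this kernel. Except with probability $D/(\delta q)$, the map $\ip X\cdot$ is injective on $V$. In that case $\ip{\nu_c}{\alpha(a)}=0$ implies $\Tr(c\ip Xv)=0$ for all $v\in V$, and these are $f$ independent conditions on $c$.
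\end{proof}

A \emph{view} is a $d$-dimensional subspace of $\K^m$. The next lemma says that nonzero labels of different views rarely share a low-rank value.

\begin{lemma}[Decoding]\label{lem:decode}
Suppose that the formula is unsatisfiable. Fix a label $\alpha_W$ for every view $W$, and a function $H:(\K^m)^g\to\Sigma$ all of whose values are low-rank. For a uniform view $W$ and a uniform $a\in W^g$,
\[
\Pr[\alpha_W\ne0\text{ and }\alpha_W(a)=H(a)]\le\delta^2 .
\]
\end{lemma}

\begin{proof}
Suppose that the probability exceeds $\eta:=\delta^2$. For $i<r$ and $j\in[\tau]$, regard the $(i,j)$-th entry of $H(a)$ as a function of $u=a^{(i)}\in\K^{mg}$. Let $\cL_{i,j}$ be the list that \Cref{thm:ldt} gives for this function, with error $\eta^2$.

Choose a random affine plane $\Pi\subseteq W^{(i)}$ through $u$. By \Cref{lem:subspace}, $\Pi$ is $O(1/q)$-close to a uniform plane. Given $\Pi$, the point $u$ is uniform in $\Pi$ and independent of $W$. So we may apply \Cref{thm:ldt} to the restriction to $\Pi$ of the $(i,j)$-th table of $\alpha_W$. With probability at most $\eta^2+O(1/q)$, this table agrees with $H$ at $u$ while no member of $\cL_{i,j}$ does. Two further events each have probability $\eta^{-O(1)}/q$ by Schwartz--Zippel. One is that the table agrees at $u$ with a member of $\cL_{i,j}$ of which it is not the restriction. The other is that two members of $\cL_{i,j}$ agree at $u$.

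Let $\cL=\prod_{i,j}\cL_{i,j}$. For $P\in\cL$, define the restriction $P|_W$ and the value $P(a)$ as for labels. Let $A_P$ be the set of all $a$ for which $P$ is the only member of $\cL$ with $P(a)=H(a)$. These sets are disjoint. Call $(W,a)$ \emph{good} if $\alpha_W=P|_W\ne0$ and $a\in A_P$ for some $P\in\cL$. A union bound over the $r\tau=o(1/\eta)$ tables shows that $(W,a)$ is good with probability at least $\eta/2$.

Draw a second point $a'\in W^g$. By convexity, both pairs are good with probability at least $\eta^2/4$. They are then good with the same $P$: if $\alpha_W=P|_W$, then $P(a')=\alpha_W(a')=H(a')$. By \Cref{lem:subspace}, the probability that $a,a'$ lie in a common set $A_P$ of density at most $\eta^2/16$ is at most $\eta^2/8$. At most $16/\eta^2$ of the sets have larger density. Hence a single $P$ satisfies
\begin{equation}\label{eq:oneP}
\Pr[\alpha_W=P|_W\ne0\text{ and }P(a)=H(a)]\ge\eta^4/128 .
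\end{equation}

Suppose that $P$ is not a global label. Then, for some $i$, it violates an identity of \eqref{eq:sumcheck}, or one of its tables fails to be linear in, or independent of, a prescribed argument. In each case we get a nonzero polynomial of degree $O(1)$ in two points of $\K^{mg}$. This polynomial vanishes on $W^{(i)}\times W^{(i)}$ whenever $P|_W$ is a label. By \Cref{lem:subspace} and Schwartz--Zippel, that happens with probability $O(1/q)$, contradicting \eqref{eq:oneP}. So $P$ is a nonzero global label. But then \eqref{eq:oneP} contradicts the second part of \Cref{lem:global}.
\end{proof}

\subsection{The Test}

The universe is the set of positions in the Hadamard codes of all views:
\[
\Omega=\{(W,\varphi):W\text{ is a view and }\varphi:\Lab(W)\to\K\text{ is $\K$-linear}\}.
\]
Since $\dim\Lab(W)\le r\tau d^g$, we have
\[
\log|\Omega|\le(dm+r\tau d^g)\log q=f^{3+2\theta}(\log f)^{O(1)}\le f^{3+3\theta}.
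\]
The sampler is shown in \Cref{fig:test}. All of its ingredients can be computed in time $2^{O(f^4)}$ by enumeration and linear algebra.

\begin{figure}[htbp]
\begin{framed}
All random choices are independent and uniform.
\begin{enumerate}
\item \textbf{Shared Point:} Choose $a=(a_1,\dots,a_g)\in(\K^m)^g$.
\item \textbf{Shifts:} Choose $c\in\K$ and $\psi_1,\dots,\psi_f\in\Sigma$. Let $\cE=\spn_{\F_2}(\psi_1,\dots,\psi_f)+\K\nu_c$.
\item \textbf{Views:} Choose $x_j^0,x_j^1\in\K^m$ for $j\in[s]$. For $y\in\{0,1\}^s$, let $b^y=(a_1,\dots,a_g,x_1^{y_1},\dots,x_s^{y_s})$ and $W_y=\spn(b^y)$. If some $W_y$ has dimension less than $d$, \emph{abort} and output $Q=\Omega$.
\item \textbf{Positions:} Choose $h_{z,J}\in\Sigma$ for all $z\in\{0,1\}^{s/2}$ and $J\in[d]^g$. Let $z(y)$ be the first half of $y$, and define
\[
\varphi_y(\alpha)=\sum_{J\in[d]^g}\big\langle h_{z(y),J},\ \alpha(b^y_{J_1},\dots,b^y_{J_g})\big\rangle\qquad(\alpha\in\Lab(W_y)).
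\]
\item \textbf{Output:} $Q=\{(W_y,\ \alpha\mapsto\varphi_y(\alpha)+\ip e{\alpha(a)}):y\in\{0,1\}^s,\ e\in\cE\}$.
\end{enumerate}
\end{framed}
\caption{Sampling the Query Set $Q$}\label{fig:test}
\end{figure}

\begin{proof}[Proof of \Cref{thm:test}]
Say that $v\in\Sigma$ \emph{survives} if $\tr\ip ev=0$ for all $e\in\cE$. Equivalently, $\ip{\nu_c}v=0$ and $\tr\ip{\psi_l}v=0$ for all $l\in[f]$.

\paragraph{Completeness.}
Take $\alpha^*$ from \Cref{lem:global}, and let $S_b=\{(W,\varphi):\tr\varphi(\alpha^*|_W)=b\}$. With probability at least $1/2$, the test does not abort and $\alpha^*(a)\ne0$. Fix such outcomes of Steps 1 and 3. The value $\alpha^*(a)$ survives with probability at least $2^{-2f}$.

The function $y\mapsto\tr\varphi_y(\alpha^*|_{W_y})$ depends $\F_2$-linearly on $(h_{z,J})$. Each value $\alpha^*(b^y_{J_1},\dots,b^y_{J_g})$ depends on at most $g$ bits of $y$. So, once $z(y)$ is fixed, the function is a polynomial of degree at most $g$ over $\F_2$. It is therefore uniformly distributed in a linear space of dimension at most $2^{s/2}(s+1)^g=8f(s+1)^g$. This space contains both constant functions, since $J=(1,\dots,g)$ contributes $\tr\ip{h_{z(y),J}}{\alpha^*(a)}$.

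If the function is the constant $b$ and $\alpha^*(a)$ survives, then $Q\subseteq S_b$. Thus
\[
\Pr[Q\subseteq S_b]\ge2^{-1-2f-8f(s+1)^g}\ge2^{-f^{1+\theta}}.
\]

\paragraph{Soundness.}
For $S\subseteq\Omega$, let $I_W(\varphi)$ indicate that $(W,\varphi)\in S$. Of any two disjoint sets, one has $\E_W\E_\varphi I_W(\varphi)\le1/2$. Fix such an $S$. We will show that $\Pr[Q\subseteq S]\le\delta^{1/4}$. If the test aborts then $Q\not\subseteq S$, so we consider only linearly independent tuples $a$. We write $W\supseteq a$ for a uniform view containing the vectors of $a$.

Expand $I_W(\varphi)=\sum_{\alpha\in\Lab(W)}\hat I_W(\alpha)(-1)^{\tr\varphi(\alpha)}$, and define
\[
\mu_a(v)=\E_{W\supseteq a}\sum_{\alpha\ne0:\ \alpha(a)=v}\hat I_W(\alpha)^2\qquad(v\in\Sigma).
\]
By Parseval's identity, $\mu_a$ has total mass at most one. Call $v$ \emph{heavy} if $\mu_a(v)\ge2^{-2f}$. Call a view \emph{sparse} if $\E_\varphi I_W(\varphi)\le3/4$. At least a third of all views are sparse. We now follow the four random steps of the test.

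\begin{itemize}
\item \textbf{Shared Point:} We claim that, except with probability $2\delta$, (i) at least a quarter of the views $W\supseteq a$ are sparse, and (ii) no heavy value is low-rank.

Let $A$ be the set of tuples violating (i), and let $\rho$ be its density. By \Cref{lem:subspace}, the density of $A$ in $W^g$ differs from $\rho$ by $O(1/q)$ in mean square. Hence
\[
\rho/3-O(q^{-1/2})\le\Pr_{W,\ a\in W^g}[W\text{ is sparse and }a\in A]\le\rho/4+O(1/q),
\]
and so $\rho\le\delta$.

Suppose that more than a $\delta$ fraction of the tuples violate (ii). Let $H(a)$ be a heavy low-rank value if there is one, and zero otherwise. For each $W$, choose $\alpha_W=\alpha$ with probability $\hat I_W(\alpha)^2$ for $\alpha\ne0$, and $\alpha_W=0$ with the remaining probability. The expectation of the probability in \Cref{lem:decode} is then at least $(1-1/q)\delta2^{-2f}>\delta^2$, a contradiction.

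\item \textbf{Shifts:} Fix $a$ satisfying (i) and (ii). There are at most $2^{2f}$ heavy values. By \eqref{eq:noise}, the probability that one of them survives is at most $2^{2f}\delta$.

Let $Z$ be the $\mu_a$-mass of the non-heavy values $v$ with $\tr\ip{\psi_l}v=0$ for all $l$. Summing over non-heavy $v_1,\dots,v_f$, we have
\[
\E[Z^f]=\sum_{v_1,\dots,v_f}2^{-f\dim_{\F_2}\spn_{\F_2}(v_1,\dots,v_f)}\prod_{j}\mu_a(v_j)\le(2\cdot2^{-f})^f .
\]
Indeed, given $v_1,\dots,v_{j-1}$, the non-heavy values in their $\F_2$-span have mass at most $2^f\cdot2^{-2f}$, and any other choice of $v_j$ contributes a factor $2^{-f}$. By Markov's inequality, $\Pr[Z>2^{-f/2}]\le2^f\delta^{1/2}$.

So, except with probability $2^{2f}\delta+2^f\delta^{1/2}$, the surviving values have $\mu_a$-mass at most $2^{-f/2}$.

\item \textbf{Views:} Fix such an $\cE$. For $W\supseteq a$, let $\bar I_W(\varphi)$ be the average of $I_W$ over the positions $\alpha\mapsto\varphi(\alpha)+\ip e{\alpha(a)}$ with $e\in\cE$. This averaging keeps exactly those Fourier coefficients $\alpha$ for which $\alpha(a)$ survives. Hence $\E_{W\supseteq a}\mathrm{Var}(\bar I_W)\le2^{-f/2}$.

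Call $W$ \emph{rejecting} if it is sparse and $\mathrm{Var}(\bar I_W)\le20\cdot2^{-f/2}$. At least a $1/4-1/20=1/5$ fraction of the views $W\supseteq a$ are rejecting. For each of them, Chebyshev's inequality gives
\begin{equation}\label{eq:reject}
\Pr_\varphi[\bar I_W(\varphi)=1]\le16\cdot20\cdot2^{-f/2}\le2^{-f/3}.
\end{equation}

Let $G(x_1,\dots,x_s)=1/2$ if $\spn(a,x_1,\dots,x_s)$ is rejecting or has dimension less than $d$, and let $G=1$ otherwise. Then $\E G\le0.9$. Put $T=2^s=64f^2$. If the test does not abort and fewer than $T/10$ of the views $W_y$ are rejecting, then the product in \Cref{lem:cube} is at least $2^{-T/10}$. So this event has probability at most
\[
2^{T/10}\big(0.9^T+7sT/\sqrt q\big)\le2\delta .
\]

\item \textbf{Positions:} Fix views of which at least $T/10$ are rejecting. Their indices have at least $2^{s/2}/10=0.8f$ distinct first halves. Keep one rejecting index $y$ for each such first half. A label is determined by its values at tuples of basis vectors, so each $\varphi_y$ is a uniform functional on $\Lab(W_y)$. The functionals that we kept are independent, since they use disjoint sets of coefficients $h_{z,J}$.

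If $Q\subseteq S$, then $\bar I_{W_y}(\varphi_y)=1$ for all of these $y$. By \eqref{eq:reject}, this has probability at most $2^{-0.8f^2/3}=\delta^{4/15}$.
\end{itemize}
Adding up the four contributions, for large $N$ we obtain
\[
\Pr[Q\subseteq S]\le2\delta+(2^{2f}\delta+2^f\delta^{1/2})+2\delta+\delta^{4/15}\le\delta^{1/4}=2^{-f^2/4}.\qedhere
\]
\end{proof}

\section{Putting Things Together: Proof of \Cref{thm:main}}

It remains to turn the test into a graph. We use the randomized product of Berman and Schnitger~\cite{BS92}.

\begin{proof}[Proof of \Cref{thm:main}]
Fix any $0<\theta\le\min\{\gamma,1/10\}$ and apply \Cref{thm:test}. Set
\[
t=\lceil f^{2+2\theta}\rceil,\qquad n=2^{tf^2/4},\qquad L=2^{\lceil tf^{1+\theta}\rceil}\ge|\Omega| .
\]
Create $n$ left vertices and $n$ right vertices. Independently for each vertex, take the union of $t$ independent samples of $Q$. Join a left vertex to a right vertex when their sets are disjoint. This takes time $2^{O(f^5)}$.

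Suppose that the formula is satisfiable. Each set lies in $S_b$ with probability at least $1/L$. By the Chernoff bound, with probability $1-o(1)$ at least $n/(2L)$ left sets lie in $S_0$ and at least $n/(2L)$ right sets lie in $S_1$. These vertices form a biclique.

Suppose that it is unsatisfiable. Call $S\subseteq\Omega$ \emph{poor} if $\Pr[Q\subseteq S]\le2^{-f^2/4}$. A fixed poor set contains the set of a given vertex with probability at most $1/n$. So it contains $2L$ of the $2n$ sets with probability at most $2^{2L}/(2L)!$. There are at most $2^L$ poor sets, so with probability $1-o(1)$ none of them does. In any biclique, the union of the left sets is disjoint from the union of the right sets, and hence one of the two unions is poor. Therefore every biclique has a side with fewer than $2L$ vertices.

The optima in the two cases differ by a factor of at least $n/(4L^2)$ for MBB, and at least $(n/(2L))^2/(2Ln)=n/(8L^3)$ for MEB. Now $\log L=O(f^{3+3\theta})$ and $\log n=\Theta(f^{4+2\theta})$, while
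\[
\frac{3+3\theta}{4+2\theta}\le\frac34+\frac{3\theta}8<\frac34+\gamma .
\]
So $8L^3<2^{(\log n)^{3/4+\gamma}}$ for large $N$. An algorithm with the stated ratio that runs in time $2^{(\log n)^{c}}$, where $c\ge1$, would thus decide 3SAT with bounded error in time $2^{O(N^{5c\theta})}$. Since $\theta$ can be arbitrarily small, this contradicts \eqref{eq:assumption}.
\end{proof}

\section{Conclusion and Open Questions}

We have shown that MBB and MEB are hard to approximate within $n/2^{(\log n)^{3/4+\gamma}}$ unless NP has randomized subexponential-time algorithms. The two new tools are a polynomial gap for the homogeneous minimum rank problem and a sampler for subspaces that uses few free bits. It would be interesting to make the reduction run in quasi-polynomial time, as it does for cliques. The obstacle is that both the size of our labels and the number of free bits grow exponentially with the number $g$ of arguments.

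The exponent $3/4$ may not be the right one for either problem. For MEB in particular, we obtain the bound only by excluding balanced bicliques. Manurangsi~\cite{Man26} asked whether MEB can be approximated as well as MBB. Could a reduction designed for unbalanced bicliques rule out a ratio of $n/2^{(\log n)^{\gamma}}$ for every $\gamma>0$?

\end{document}
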